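\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{\mathscr E}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\textsf{#1}}}

\title[Quasilinear singular SPDEs on closed manifolds]{Global well-posedness for quasilinear singular SPDEs on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

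\begin{document}

\begin{abstract}
We prove that the quasilinear generalised (PAM) and (KPZ) equations on a closed manifold of any dimension are well-posed globally in time, after renormalisation by local counterterms. The noise is Gaussian, need not be stationary, and may have any subcritical regularity short of the threshold of variance blow-up. The initial condition is any H\"older function. In place of an infinite paracontrolled expansion we use finitely many correctors, which we estimate along a flow equation.
\end{abstract}

\maketitle

\section{Introduction}

We consider the quasilinear singular stochastic partial differential equation
\begin{equation}\label{EqMain}
\sE[u]:=\partial_tu-d(u)Au-g(u)|\nabla u|^2=f(u)\zeta,\qquad u(0)=u_0,
\end{equation}
for a real-valued unknown on a closed manifold $M$ of dimension $n\ge1$. Here $A=\sum_iA_i^2$ is an elliptic operator built from smooth vector fields, and $|\nabla u|^2=\sum_i(A_iu)^2$. The functions $d,f,g$ are smooth and bounded, together with all their derivatives, and $\inf d>0$. The noise $\zeta$ has parabolic regularity just below $\alpha-2$, so the equation is subcritical when $\alpha>0$. This is the quasilinear generalised (KPZ) equation, or the quasilinear generalised (PAM) equation if $g=0$.

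Bailleul and Mouzard \cite{BM} solved the latter for $n=3$, $2/5<\alpha<1/2$ and $u_0\in C^{4\alpha}$, on a short time interval. They assume that an infinite family of renormalised functions of the noise is given and obeys a geometric growth bound. We treat every dimension, the full subcritical range, all H\"older initial conditions and all times, and we carry out the renormalisation for Gaussian noises.

\smallskip

The first results on equations of this type, by Otto and Weber \cite{OW}, Furlan and Gubinelli \cite{FG} and Bailleul, Debussche and Hofmanov\'a \cite{BDH}, concern the range $\alpha>2/3$ on a torus. Gerencs\'er and Hairer \cite{GH} gave a general local in time theory in flat space, with counterterms that may be nonlocal. In dimension one, local counterterms were obtained by Gerencs\'er \cite{Ger}, by Bruned, Gerencs\'er and Nadeem \cite{BGN} and by Bruned and Dotsenko \cite{BD}. Bailleul, Hoshino and Kusuoka \cite{BHK} covered the full subcritical range on the circle, locally in time and conditionally on the convergence of their model. For an additive noise in flat space, Otto, Sauer, Smith and Weber \cite{OSSW} proved local a priori estimates in that range, and Linares, Otto, Tempelmayr and Tsatsoulis \cite{LOTT} proved the stochastic estimates.

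Less is known for long times. Global solutions of the semilinear equations on a torus were obtained in the full subcritical range by Esquivel and Schwarzfischer \cite{ES} for (PAM), and by Sauer and Steele \cite{SS} for (KPZ) on the circle; see \cite{CFW,SZZ} for earlier results. For the quasilinear equation on the circle with spacetime white noise, global solutions are obtained in \cite{BGN} from It\^o calculus. On manifolds, Hairer and Singh \cite{HSi} developed the analytic and algebraic parts of regularity structures. Broux, Singh and Steele \cite{BSS} proved the stochastic estimates for semilinear equations with variable coefficients and stationary noise in flat space, and point out that a geometric version is missing. See also \cite{FMM} for some linear equations without translation invariance. To our knowledge, the convergence result below is new on a general manifold even for constant $d$, and the global bound is new in this range even on a torus.

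\smallskip

$\bullet$ Let $\zeta$ be a centred Gaussian random distribution on $\R\times M$. We make one assumption on it.

\medskip
\noindent\textbf{\textsf{Assumption (N).}} \emph{There are exponents $0<s<\alpha<1$ and a constant $C$ such that
\[
\E\big[\zeta(\varphi)^2\big]\le C\mu^{2\alpha-4}
\]
for all $0<\mu\le1$ and all smooth $\varphi$ supported in a parabolic ball of radius $\mu$ with $\|\varphi\|_\infty+\mu^s[\varphi]_s\le\mu^{-n-2}$.}
\medskip

If $n\ge2$, this holds for any $\alpha\in(0,1)$ and any covariance function bounded by a multiple of the power $2\alpha-4$ of the parabolic distance. It holds for spacetime white noise if $n=1$, and for space white noise if $n\le3$. For fractional derivatives of these white noises, the condition $s<\alpha$ reads $\alpha>1/4$ in the spacetime case and $\alpha>1-n/4$ in the space case. These are the thresholds at which the variance of the second order terms becomes infinite; see \cite{Hos,Hai}.

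A \emph{regularisation} of $\zeta$ is a family $(\zeta_\eps)$ of centred Gaussian fields that satisfy (N) uniformly in $\eps$, with $\zeta_\eps(\varphi)\to\zeta(\varphi)$ in $L^2$ for each test function $\varphi$. We also ask that, for each $\eps$, the $C^{1/2}$ norm of $\zeta_\eps$ on unit balls have a second moment bounded uniformly in the centre. Mollifications are examples. Our main result, Theorem \ref{ThmMain}, provides deterministic functions $c_\eps$ and vector fields $b_\eps$ such that the solutions of
\begin{equation}\label{EqRen}
\sE[u_\eps]=f(u_\eps)\zeta_\eps+c_\eps(\cdot,u_\eps)+b_\eps(\cdot,u_\eps)\cdot\nabla u_\eps,\qquad u_\eps(0)=u_0,
\end{equation}
converge in probability in $C^\beta([0,T]\times M)$, for all $T<\infty$, $0<\beta<\alpha$ and $u_0\in C^\beta(M)$. The limit does not depend on the regularisation.

\smallskip

Here is the idea. Let $\psi$ be smooth at scale $\mu$, and let $K_\mu$ be a mass term of size $\mu^{-2}$ that only acts on larger scales. Solve
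\[
\sE[\psi+w]+K_\mu w=\sE[\psi]+\lambda f(\psi+w)\zeta
\]
as a formal series $w=\sum_k\lambda^kw^{(k)}_\mu[\psi]$. Each order is obtained by inverting the linearisation at $\psi$ of the full quasilinear operator. The infinite expansion of \cite{BM} comes from freezing the diffusivity. As nothing is frozen here, $w^{(k)}_\mu$ has size $\mu^{k\alpha}$, and $\lfloor2/\alpha\rfloor$ terms describe a solution with an error $o(\mu^2)$. The smooth part of the solution then solves the noiseless equation up to a controlled forcing term, and the Krylov--Safonov estimate applies to it.

Several ingredients come from earlier work. We estimate the correctors along a flow equation, integrating the relevant terms from large scales and the others from small scales, and we control the remainder along the flow. This is Duch's method \cite{Duch}, which builds on Polchinski's work and on \cite{Kup}; see also \cite{DGR,CF}. Splitting the stochastic estimates into a mean, fixed by the counterterms, and a variance, bounded by the Poincar\'e inequality, comes from \cite{LOTT}; see also \cite{HSt,BH}. Massive correctors are a standard tool in homogenisation \cite{GO}. Our notion of solution is in the spirit of Davie's \cite{Dav}. The uniform bound by comparison with solutions started from constants is the argument of \cite{ES}.

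\smallskip

Section \ref{SecCorrectors} introduces the correctors. Section \ref{SecPathwise} proves pathwise global well-posedness, Theorem \ref{ThmPathwise}. Section \ref{SecRen} constructs the counterterms and proves Theorem \ref{ThmMain}. Three lemmas from classical parabolic theory are proved in Appendix \ref{AppLinear}.

\medskip
\noindent\textbf{\textsf{Notations.}} We give $M$ the metric defined by the principal symbol of $A$, so that $A-\Delta$ is a vector field. Points of $\cM:=\R\times M$ are written $z=(t,x)$ or $y$, and $t_y$ is the time coordinate of $y$. The parabolic distance is $\rho(z,z')=|t-t'|^{1/2}+\dist(x,x')$, its balls are $Q_\mu(z)$, and
\[
\Gamma_\mu(y,z):=1+\rho(y,z)/\mu .
\]
H\"older spaces $C^q$ and seminorms $[\cdot]_\beta$ are parabolic. A dot is a derivative in the scale, and $D$ is a derivative in $\psi$. All functions on $\cM$ grow at most polynomially.

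\section{Massive correctors}\label{SecCorrectors}

\subsection{Scales and smoothing}

For $q>0$ not an integer, let $|v|_{q,\mu,z}$ be the $C^q$ norm of $v$ on $Q_\mu(z)$, in which a derivative or seminorm of parabolic order $j$ carries the factor $\mu^j$. For $q=0$ we take the supremum norm. A \emph{$q$-bump at $(\mu,z)$} is a $C^q$ function $\varphi$ supported in $Q_\mu(z)$ with $|\varphi|_{q,\mu,z}\le\mu^{-n-2}$. Let $|v|_{-q,\mu,z}$ be the supremum of $|\la v,\varphi\ra|$ over these bumps. For either sign of $q$, set
\[
\|v\|_{q,\mu,z,P}:=\sup_y\ \Gamma_\mu(y,z)^{-P}|v|_{q,\mu,y}.
\]
For $\nu\le\mu$ and $q\ge0$ one has
\begin{equation}\label{EqScales}
|v|_{q,\nu,z}\le|v|_{q,\mu,z},\qquad \|v\|_{q,\nu,y,P}\le\Gamma_\mu(y,z)^P\|v\|_{q,\mu,z,P}.
\end{equation}
A family of linear operators $T_\mu$ is \emph{local from $\cC^q$ to $\cC^{q'}$} if $|T_\mu v|_{q',\mu,z}\le C_P\|v\|_{q,\mu,z,P}$ for every $P$. For multilinear operators we ask for the same bound with the product of the norms. Local operators can be composed, and they preserve growth and decay in powers of $\Gamma_\mu(\cdot,z)$.

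Fix an even smooth function $\varrho$ of integral $1$ supported in $[-1/4,1/4]$. Let $J_\mu$ be the product of $\widehat\varrho(\mu\sqrt{-\Delta})$ and of the convolution in time with $\mu^{-2}\varrho(\cdot/\mu^2)$. Then $J_\mu1=1$, and $J_\mu$ commutes with time translations and isometries. Its kernel is symmetric and, by finite propagation speed \cite{CGT}, supported where $\rho<\mu$. The derivatives of parabolic order $j$ of the kernels of $J_\mu$ and $\mu\dot J_\mu$ are $O(\mu^{-n-2-j})$. Writing $\varphi=\int J_\mu(\cdot,y)\varphi\,dy$ decomposes a test function into bumps, and gives
\begin{equation}\label{EqPairing}
|\la v,\varphi\ra|\lesssim\int|v|_{-q,\mu,y}\,|\varphi|_{q,\mu,y}\,dy .
\end{equation}
We use the same decomposition when $v$ is random.

Given small constants $\gamma$ and $\eta$, set
\[
K_\mu:=\mu^{-2}J_{\gamma\mu}^2,\qquad \cB_\mu:=\Big\{\psi\text{ bounded}\ ;\ \sup_z|\psi-\psi(z)|_{5/2,\mu,z}<\eta\Big\}.
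\]
The set $\cB_\mu$ is convex, contains the constants, and is contained in $\cB_\nu$ for $\nu\le\mu$. The operators $\mu^2K_\mu$ and $\mu^3\dot K_\mu$ are local from any $\cC^q$ to any $\cC^{q'}$. The linearisation of $\sE$ at $\psi$ is
\[
L_\psi=\partial_t-d(\psi)A-2g(\psi)\nabla\psi\cdot\nabla-d'(\psi)A\psi-g'(\psi)|\nabla\psi|^2 .
\]
Fix a large non-integer $r$, which will depend only on $n$ and $\alpha$. Let $\cB'_\mu$ be the convex set of $\psi\in\cB_\mu$ with $|\psi-\psi(z)|_{r+2,\mu,z}\le1$ for all $z$. The next two lemmas are proved in Appendix \ref{AppLinear}.

\begin{lem}\label{LemG}
There are $\gamma,\eta,\mu_*>0$, independent of $r$, such that for $\mu\le\mu_*$ and $\psi\in\cB_\mu$ the operators $L_\psi+K_\mu$ and $L^*_\psi+K_\mu$ have inverses $G_\mu=G_\mu[\psi]$ and $G_\mu^*$, adjoint to each other. The operators $\mu^{-2}G_\mu$ and $\mu^{-2}G^*_\mu$, and their derivatives of any order in $\psi$, are local from $\cC^{1/2}$ to $\cC^{5/2}$, with directions in $\cC^{5/2}$. For $\psi\in\cB'_\mu$ they are local from $\cC^r$ to $\cC^{r+2}$, with directions in $\cC^{r+2}$. All bounds are uniform in $\psi$.
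\end{lem}

We fix these constants and only consider scales $\mu\le\mu_*$. Set $\omega_\mu(U):=\sup_{\rho(y,z)\le\mu}|U(y)-U(z)|$.

\begin{lem}\label{LemPsi}
There is $\eta_1>0$ such that to each bounded continuous $U$ with $\omega_\mu(U)\le\eta_1$ one can associate a solution $\psi_\mu=\Psi_\mu[U]\in\cB'_\mu$ of
\begin{equation}\label{EqPsi}
\sE[\psi_\mu]=K_\mu(U-\psi_\mu),\qquad\text{with}\qquad|\psi_\mu-U(z)|_{r+2,\mu,z}\lesssim\omega_\mu(U)
\end{equation}
and $\|U-\psi_\mu\|_\infty\le1$. It is continuously differentiable in $\mu$, and
\begin{equation}\label{EqPsiDot}
\dot\psi_\mu=G_\mu[\psi_\mu]\dot K_\mu(U-\psi_\mu).
\end{equation}
If $U'$ is a second such function and $\delta$ denotes differences, then for $0<\beta\le1$
\[
|\delta\psi_\mu|_{r+2,\mu,z}\lesssim\|\delta U\|_\infty,\qquad
\|\delta U-\delta\psi_\mu\|_\infty\lesssim[\delta U]_\beta\,\mu^\beta+\big(\omega_\mu(U)+\omega_\mu(U')\big)\|\delta U\|_\infty .
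\]
\end{lem}

\subsection{The correctors and their flow}

Set $N:=\lfloor2/\alpha\rfloor$. A \emph{driver} is a family of maps
\[
F^{(k)}[u]=c^{(k)}(\cdot,u)+b^{(k)}(\cdot,u)\cdot\nabla u,\qquad1\le k\le N .
\]
We ask that $c^{(k)}(z,\theta)$, $b^{(k)}(z,\theta)$ and each of their derivatives in $\theta\in\R$ be $C^{1/2}$ in $z$, uniformly in $\theta$, with local norms that grow at most polynomially in $t$. Write $\sE^\lambda:=\sE-\sum_k\lambda^kF^{(k)}$. The \emph{correctors} of the driver are the coefficients of the solution $w=\sum_{k=1}^N\lambda^kw^{(k)}_\mu[\psi]$ of
\begin{equation}\label{EqCorrector}
\sE^\lambda[\psi+w]+K_\mu w=\sE[\psi]\quad\text{modulo }\lambda^{N+1},\qquad\psi\in\cB_\mu .
\end{equation}
At order $k$ this equation reads
\begin{equation}\label{EqRecursion}
(L_\psi+K_\mu)w^{(k)}_\mu=F^{(k)}[\psi]+\mathcal P^{(k)},
\end{equation}
where $\mathcal P^{(k)}$ is a linear combination of terms $D^j\sE[\psi]$ with $j\ge2$ and $D^jF^{(i)}[\psi]$ with $j\ge1$, applied to correctors of order less than $k$. So the correctors are well defined by induction. Their derivatives in $\psi$ are given by the Leibniz rule, and the resulting formulas extend to directions of polynomial growth.

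We say that a family of maps $T_\mu$ on $\cB_\mu$ is \emph{$O(\mu^a)$ in $\cC^q$} if, for all $j,P\ge0$,
\[
\big|D^jT_\mu[\psi](\phi_1,\dots,\phi_j)\big|_{q,\mu,z}\le C_{j,P}\,\mu^a\prod_i\|\phi_i\|_{5/2,\mu,z,P}.
\]
Define
\begin{equation}\label{EqB}
B^{(k)}_\mu:=\sum_{i+i'=k}Dw^{(i)}_\mu\big(G_\mu\dot K_\mu w^{(i')}_\mu\big).
\end{equation}
This only involves correctors of order less than $k$.

\begin{lem}\label{LemFlow}
\textup{(a)} One has $\dot w^{(k)}_\mu=-G_\mu\dot K_\mu w_\mu^{(k)}-B^{(k)}_\mu$.

\textup{(b)} With constants that depend on the driver and grow at most polynomially in $t$, the correctors are $O(\mu)$ in $\cC^{5/2}$. Suppose that $\psi$ and the directions have gradients bounded in $\cC^{1/2}$, uniformly in $\mu$. Then $w^{(k)}_\mu$ and $B^{(k)}_\mu$ are $O(\mu^2)$ in $\cC^{5/2}$, and $\mathcal P^{(k)}$ is $O(\mu)$ in $\cC^{1/2}$.

\textup{(c)} For $\psi\in\cB_\mu$ one has
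\begin{equation}\label{EqIntegrated}
(L_\psi+K_\mu)w_\mu^{(k)}[\psi]=F^{(k)}[\psi]-\int_0^\mu(L_\psi+K_\nu)B^{(k)}_\nu[\psi]\,d\nu,
\end{equation}
and this identity can be differentiated in $\psi$ under the integral.
\end{lem}

\begin{proof}
(a) The operator $\mathscr L:=D\sE^\lambda[\psi+w]+K_\mu$ is injective on formal series, since its constant term is $L_\psi+K_\mu$. Differentiating \eqref{EqCorrector} in $\psi$ and in $\mu$ gives
\[
\mathscr L(\phi+Dw\,\phi)=(L_\psi+K_\mu)\phi,\qquad\mathscr L\dot w=-\dot K_\mu w .
\]
The choice $\phi=-G_\mu\dot K_\mu w$ gives $\dot w=\phi+Dw\,\phi$.

(b) In $\cC^{1/2}$, the map $\sE$ is $O(\mu^{-2})$ and $F^{(i)}$ is $O(\mu^{-1})$. By \eqref{EqRecursion} and Lemma \ref{LemG}, induction gives $w^{(k)}_\mu=O(\mu)$. With bounded gradients, $F^{(k)}[\psi]$ is $O(1)$. If the lower order correctors are $O(\mu^2)$, then $\mathcal P^{(k)}=O(\mu)$, and so $w^{(k)}_\mu=O(\mu^2)$. In \eqref{EqB} the three factors $Dw$, $G\dot K$ and $w$ are $O(\mu)$, $O(\mu^{-1})$ and $O(\mu^2)$.

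(c) By (a), the derivative in $\nu$ of $(L_\psi+K_\nu)w^{(k)}_\nu$ is $-(L_\psi+K_\nu)B^{(k)}_\nu$. For fixed $\psi$ and fixed directions, (b) shows that this derivative is bounded as $\nu\to0$, and that $(L_\psi+K_\nu)w^{(k)}_\nu\to F^{(k)}[\psi]$.
\end{proof}

\subsection{Enhanced noises and solutions}

Fix $0<\beta<\kappa<\alpha$, with $\kappa$ so close to $\alpha$ that
\[
\varsigma:=(N+1)\kappa-2\in(0,1).
\]
For a bounded interval $\cI$ and a family $\bw=(w^{(k)}_\mu)$, set
\[
\|\bw\|_\cI:=\sup\frac{\big|D^jw^{(k)}_\mu[\psi](\phi_1,\dots,\phi_j)\big|_{-r,\mu,z}}{\mu^{k\kappa}(1+|t|)} .
\]
The supremum is over $k\le N$, $0\le j\le2$, $\mu\le\mu_*$, $z\in\cM$, all $\psi\in\cB'_\mu$ with values in $\cI$, and all directions with $\|\phi_i\|_{r,\mu,z,6}\le1$.

\begin{defn}
A \emph{smooth enhanced noise} is the family of correctors of a driver, when all the seminorms $\|\bw\|_\cI$ are finite. An \emph{enhanced noise} is a limit of smooth ones for all these seminorms. It is \emph{tame} if $\|\bw\|_{[l-2,l+2]}$ has a finite lower limit both as $l\to+\infty$ and as $l\to-\infty$ along the integers.
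\end{defn}

Given a compact time interval $I$ and a continuous function $u$ on $I\times M$, let $U$ be the extension of $u$ to $\cM$ that is constant in time on each side of $I$. For small $\mu$, set
\[
\psi_\mu:=\Psi_\mu[U],\qquad V_\mu:=U-\psi_\mu,\qquad R_\mu:=V_\mu-\sum_{k\le N}w_\mu^{(k)}[\psi_\mu].
\]
The effect of the ends of $I$ is measured by
\[
\pi_\mu(t):=\big(1+\mu^{-2}\dist(t,\R\setminus I)\big)^{-2}.
\]

\begin{defn}\label{DefSol}
A function $u\in C^\beta(I_0\times M)$ is a \emph{solution driven by $\bw$} if, for every compact interval $I\subset I_0$, the remainder associated with the restriction of $u$ to $I\times M$ satisfies
\[
|R_\mu|_{-r,\mu,z}\lesssim\mu^{2+\varsigma}+\mu^\beta\pi_\mu(t)
\]
for all small $\mu$ and all $z\in I\times M$.
\end{defn}

Such a function is also a solution for any smaller exponent $\beta$. Let $\Phi$ be an increasing solution of $\Phi''=(g/d)\Phi'$. It removes the quadratic term:
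\begin{equation}\label{EqPhi}
\big(\partial_t-d(v)A\big)\Phi(v)=\Phi'(v)\,\sE[v].
\end{equation}
For a driver, the equation $\sE[u]=\sum_kF^{(k)}[u]$ is covered by classical theory \cite{Lie}. The maximum principle bounds $u$, and \eqref{EqPhi} with the Krylov--Safonov and Schauder estimates gives a unique global solution. It belongs to $C^{5/2}([0,T]\times M)$ if $u_0\in C^{5/2}$, and these solutions obey the comparison principle. If $u_0\in C^\beta$, the classical solution is $C^\beta$ up to time $0$, is $C^{5/2}$ for positive times, and is the uniform limit of the solutions started from mollifications of $u_0$.

\begin{lem}\label{LemClassical}
If $\bw$ is the smooth enhanced noise of a driver, every $C^{5/2}$ solution of $\sE[u]=\sum_kF^{(k)}[u]$ is a solution driven by $\bw$.
\end{lem}

\begin{proof}
Constants may depend on $u$ and on the driver. The derivatives $\partial_tU$, $\nabla U$ and $\nabla^2U$ are bounded, so $\omega_\mu(U)\lesssim\mu$. By \eqref{EqPsi}, $|V_\mu|\lesssim\mu$, $|\nabla\psi_\mu|_{1/2,\mu,z}\lesssim1$ and $|A\psi_\mu|\lesssim\mu^{-1}$. Moreover
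\[
(L_{\psi_\mu}+K_\mu)V_\mu=\sE[U]-q_\mu,\qquad q_\mu:=\sE[U]-\sE[\psi_\mu]-L_{\psi_\mu}V_\mu .
\]
The second order part of $q_\mu$ is $d'(\psi_\mu)V_\mu A\psi_\mu-(d(U)-d(\psi_\mu))AU$, so $|q_\mu|\lesssim\mu^{-1}|V_\mu|+|\nabla V_\mu|\lesssim1$. Testing against $G_\mu^*\varphi$ gives $|V_\mu|_{-r,\mu,z}\lesssim\mu^2$, and then $|\dot\psi_\mu|_{r+2,\mu,z}\lesssim\mu$ by \eqref{EqPsiDot}. Since $V_\mu=-\int_0^\mu\dot\psi_\nu\,d\nu$, we get $|V_\mu|\lesssim\mu^2$ and $|\nabla V_\mu|\lesssim\mu$. Hence $|q_\mu|\lesssim\mu$. With Lemma \ref{LemFlow}(b), this gives
\[
(L_{\psi_\mu}+K_\mu)R_\mu=\sE[U]-\sum_kF^{(k)}[U]+O(\mu).
\]
The right hand side is $O(\mu)$ on $I\times M$ and polynomially bounded elsewhere. Testing again against $G^*_\mu\varphi$ gives $|R_\mu|_{-r,\mu,z}\lesssim\mu^3+\mu^2\pi_\mu(t)$ for $t\in I$.
\end{proof}

\section{Quasilinear generalised (KPZ) equation}\label{SecPathwise}

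This section is deterministic. We bound the remainder, deduce H\"older estimates for bounded solutions, and then bound the solutions themselves.

In Steps 1 and 2, we consider two solutions $u,u'$ on an interval $I\subset[0,T]$ with left end $t_0$, driven by enhanced noises $\bw,\bw'$. Their values lie in an interval $\cI$, at distance at least $1$ from its complement, and $\|\bw\|_\cI,\|\bw'\|_\cI\le Z$. For statements on one solution, take $u'=u$ and $\bw'=\bw$. We write $\delta$ for the difference of unprimed and primed objects, and set
\begin{gather*}
\Lambda:=1+\max\big([u]_\beta,[u']_\beta\big),\qquad\Upsilon:=\|\delta u\|_{C^\beta(I\times M)}+\|\delta\bw\|_\cI,\\
\sigma_\mu:=\Lambda\mu^\beta,\qquad m_\mu(t):=\mu^{2+\varsigma}+\sigma_\mu\pi_\mu(t).
\end{gather*}

\step{Step 1. The remainder.} The bound in Definition \ref{DefSol} improves itself to a uniform one.

\begin{prop}\label{PropRemainder}
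There are $\eta_0$ and $C$, depending on $Z$ and $T$ but not on $\Lambda$, $I$ or $\cI$, such that for all $\mu\le\mu_0:=(\eta_0/\Lambda)^{1/\beta}$ and $z\in\cM$,
\begin{equation}\label{EqRemainder}
|R_\mu|_{-r,\mu,z}\le C\,m_\mu(t)(1+|t|),\qquad|\delta R_\mu|_{-r,\mu,z}\le C\,\Upsilon m_\mu(t)(1+|t|).
\end{equation}
\end{prop}

\begin{proof}
Take $\eta_0\le\min(\eta_1,\mu_*^\beta)$. For $\nu\le\mu_0$, Lemma \ref{LemPsi} and the definition of $\|\bw\|_\cI$ give the crude bounds
\begin{equation}\label{EqCrude}
\|V_\nu\|_\infty+\nu|\dot\psi_\nu|_{r+2,\nu,z}\lesssim\sigma_\nu,\qquad|R_\nu|_{-r,\nu,z}\lesssim\sigma_\nu(1+|t|).
\end{equation}
They also give $|\delta\psi_\nu|_{r+2,\nu,z}\lesssim\Upsilon$, and \eqref{EqCrude} for $\delta V$, $\delta\dot\psi$ and $\delta R$ with an extra factor $\Upsilon$. This proves \eqref{EqRemainder} for $t\notin I$. Together with Definition \ref{DefSol}, it shows that
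\[
S:=\sup_{\nu\le\mu_0,\ z}\frac{|R_\nu|_{-r,\nu,z}}{m_\nu(t)(1+|t|)}<\infty .
\]

$\bullet$ \emph{An identity.} Suppose first that $\bw$ is smooth, and write $Dw=\sum_kDw^{(k)}_\nu[\psi_\nu]$. By \eqref{EqPsiDot} and Lemma \ref{LemFlow}(a),
\[
\dot R_\nu=-G_\nu\dot K_\nu R_\nu-Dw\big(G_\nu\dot K_\nu R_\nu\big)-H_\nu,\qquad H_\nu:=\sum_{i,i'\le N<i+i'}Dw_\nu^{(i)}\big(G_\nu\dot K_\nu w_\nu^{(i')}\big),
\]
where everything is evaluated at $\psi_\nu$. Fix $\mu\le\mu_0$, a point $z\in I\times M$ and an $r$-bump $\varphi$ at $(\mu,z)$. By Lemma \ref{LemG}, the function $\chi:=G_\mu^*[\psi_\mu]\varphi$ satisfies
\[
|\chi|_{r+2,\mu,y}\lesssim k_\mu(y):=\mu^{-n}\Gamma_\mu(y,z)^{-n-10}.
\]
Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. With $I=[t_0,t_0']$, set
\[
\vartheta_\nu(t):=\vartheta\Big(\frac{t-t_0}{\nu^2}\Big)\vartheta\Big(\frac{t_0'-t}{\nu^2}\Big),\qquad\Xi_\nu:=(L^*_{\psi_\nu}+K_\nu)(\vartheta_\nu\chi).
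\]
When we differentiate $\la R_\nu,\Xi_\nu\ra$, the term $-G_\nu\dot K_\nu R_\nu$ cancels the derivative of $K_\nu$. This leaves
\begin{equation}\label{EqIdentity}
\begin{split}
\frac d{d\nu}\la R_\nu,\Xi_\nu\ra={}&-\big\la Dw(G_\nu\dot K_\nu R_\nu)+H_\nu,\Xi_\nu\big\ra+\big\la R_\nu,(\partial_\nu L^*_{\psi_\nu})(\vartheta_\nu\chi)\big\ra\\
&+\big\la R_\nu,(L^*_{\psi_\nu}+K_\nu)(\dot\vartheta_\nu\chi)\big\ra .
\end{split}
\end{equation}
We have not used that $u$ is a solution to derive this, and each term is continuous in $\bw$. So the integrated form of \eqref{EqIdentity} holds for every enhanced noise.

$\bullet$ \emph{The first bound.} We estimate \eqref{EqIdentity} by \eqref{EqPairing} at scale $\nu$. Because of $\vartheta_\nu$, only points $y\in I\times M$ contribute. The weight $m_\nu(t)(1+|t|)$ changes by at most a factor $\Gamma_\nu^6$ between two points. So, in the norm $|\cdot|_{-r,\nu,y}$,
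\[
Dw(G_\nu\dot K_\nu R_\nu)\quad\text{is}\quad\lesssim\nu^{\kappa-1}S\,m_\nu(t_y),\qquad\qquad H_\nu\quad\text{is}\quad\lesssim\nu^{1+\varsigma}.
\]
In the norm $|\cdot|_{r,\nu,y}$, the three test functions in \eqref{EqIdentity} are bounded by multiples of $\nu^{-2}k_\mu(y)$, $\sigma_\nu\nu^{-3}k_\mu(y)$ and $\nu^{-3}\pi_\nu(t_y)k_\mu(y)$. We use the definition of $S$ in the second pairing and \eqref{EqCrude} in the third. As $\nu^\kappa\le\sigma_\nu$, the right hand side of \eqref{EqIdentity} is at most a multiple of
\[
\nu^{-3}(1+S\sigma_\nu)\int_{I\times M}m_\nu(t_y)k_\mu(y)\,dy .
\]
Now $\int k_\mu\lesssim\mu^2$, and
\[
\int_{I\times M}\pi_\nu(t_y)k_\mu(y)\,dy\lesssim\nu^2\pi_\mu(t).
\]
To see the latter, recall that $\int_I\pi_\nu\le2\nu^2$. This suffices if $\tau:=\dist(t,\R\setminus I)\le\mu^2$. Otherwise, use the decay of $k_\mu$ where $|t_y-t|\ge\tau/2$, and the bound $\pi_\nu(t_y)\lesssim(\nu/\mu)^4\pi_\mu(t)$ elsewhere. We obtain
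\begin{equation}\label{EqIntegrand}
\Big|\frac d{d\nu}\la R_\nu,\Xi_\nu\ra\Big|\lesssim\nu^{-1}(1+S\sigma_\nu)\big(\mu^2\nu^\varsigma+\sigma_\nu\pi_\mu(t)\big).
\end{equation}
The same estimates give $|\la R_\nu,\Xi_\nu\ra|\lesssim S(\mu^2\nu^\varsigma+\sigma_\nu)$, which tends to $0$ with $\nu$. At the other end,
\[
\la R_\mu,\varphi\ra-\la R_\mu,\Xi_\mu\ra=\big\la R_\mu,(L^*_{\psi_\mu}+K_\mu)((1-\vartheta_\mu)\chi)\big\ra=O\big(\sigma_\mu\pi_\mu(t)\big)
\]
by \eqref{EqCrude}. Integrating \eqref{EqIntegrand} gives $|\la R_\mu,\varphi\ra|\lesssim(1+S\sigma_\mu)m_\mu(t)$. Hence $S\le C+C\eta_0S$, and $S\le2C$ for small $\eta_0$.

$\bullet$ \emph{The second bound.} Define $S_\delta$ as $S$, with $\delta R$ in place of $R$. It is finite. Identity \eqref{EqIdentity} holds for the primed objects with the same function $\chi$. Subtract the two identities, changing one factor at a time. The differences of $G_\nu$, $L^*_{\psi_\nu}$, $\partial_\nu L^*_{\psi_\nu}$, $w_\nu^{(k)}[\psi_\nu]$ and $Dw_\nu^{(k)}[\psi_\nu]$ obey the bounds used above for these objects, with an extra factor $\Upsilon$. This follows from the bounds on $\delta\psi$ and $\delta\dot\psi$, the convexity of $\cB'_\nu$, Lemma \ref{LemG}, and the cases $j=1,2$ in the definition of $\|\bw\|_\cI$. Where the difference falls on $R$, we use $S_\delta$ in the first two pairings, and the crude bound on $\delta R$ in the terms containing $\dot\vartheta_\nu$ or $1-\vartheta_\mu$. Since $R$ and $R'$ satisfy the first bound in \eqref{EqRemainder}, we get $S_\delta\le C\Upsilon+C\eta_0S_\delta$. We conclude by decreasing $\eta_0$.
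\end{proof}

Insert $V_\mu=\sum_kw^{(k)}_\mu[\psi_\mu]+R_\mu$ in \eqref{EqPsi} and \eqref{EqPsiDot}. We obtain, on $I\times M$ and for $\mu\le\mu_0$,
\begin{equation}\label{EqEffective}
\begin{split}
\mu^2|\sE[\psi_\mu]|+\mu|\dot\psi_\mu|&\lesssim\mu^\kappa+\sigma_\mu\pi_\mu(t),\\
\mu^2|\delta\sE[\psi_\mu]|+\mu|\delta\dot\psi_\mu|&\lesssim\Upsilon\big(\mu^\kappa+\sigma_\mu\pi_\mu(t)\big).
\end{split}
\end{equation}

\step{Step 2. H\"older estimates.} We use the following consequence of the Krylov--Safonov estimate, proved in Appendix \ref{AppLinear}.

\begin{lem}\label{LemHolder}
Let $W\in C^\beta(I\times M)$, $H\ge0$ and $0<\ell_0\le1$. Assume that for every $[t_1,t_2]\subset I$ of length $\ell^2\le\ell_0^2$ there are a H\"older continuous function $\mathsf a$ with values in $[\inf d,\sup d]$ and a continuous function $\widetilde W$ on $[t_1,t_2]\times M$ with the following properties. The function $\widetilde W$ equals $W$ at times $t_1$ and $t_2$, it is locally Lipschitz in $t$ and $C^2$ in $x$ in between, and
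\[
\int_{t_1}^{t_2}\big\|(\partial_t-\mathsf aA)\widetilde W\big\|_{L^\infty(M)}\,dt\le H\ell^\beta .
\]
Then $[W]_\beta\le C\big(H+[W(t_0)]_\beta+\ell_0^{-\beta}\|W\|_\infty\big)$. There is $\beta_0>0$ such that, for $\beta<\beta_0$, the constant $C$ depends only on $\beta$, $A$ and $d$. For $\beta_0\le\beta<1$ it also depends on a bound for some fixed H\"older norm of the functions $\mathsf a$.
\end{lem}

\begin{prop}\label{PropHolder}
There is a constant $C$, depending only on $Z$, $T$, the length of $\cI$ and a bound on $[u(t_0)]_\beta$ and $[u'(t_0)]_\beta$, such that
\[
[u]_\beta\le C,\qquad\|\delta u\|_{C^\beta(I\times M)}\le C\big(\|\delta u(t_0)\|_{C^\beta(M)}+\|\delta\bw\|_\cI\big).
\]
\end{prop}

\begin{proof}
Normalise $\Phi$ by $\Phi=0$ and $\Phi'=1$ at the centre of $\cI$. Then $\Phi$, its derivatives and $1/\Phi'$ are bounded on $\cI$ in terms of its length. Let $\Theta\ge1$, and let $[t_1,t_2]\subset I$ have length $\ell^2$, with $\ell\le\min(1,\Theta\mu_0)$. We let the scale depend on time:
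\[
h(t):=\min(t-t_1,t_2-t),\qquad\mu(t):=\Theta^{-1}h(t)^{1/2},\qquad\widetilde\psi(t):=\psi_{\mu(t)}(t).
\]
Then $\widetilde\psi=u$ at times $t_1$ and $t_2$. For $\beta'\le\beta$ we have $[\widetilde\psi]_{\beta'}\lesssim[u]_{\beta'}$. Indeed $|\mu(t)-\mu(t')|\le\rho(z,z')$. If $\mu(t)\le2\rho(z,z')$, compare $\widetilde\psi$ with $u$ at both points. Otherwise use the bounds on the derivatives of $\psi_\mu$ in $z$ and $\mu$ from Lemma \ref{LemPsi}.

We have $\sE[\widetilde\psi]=\sE[\psi_\mu]+\mu'(t)\dot\psi_\mu$, with $|\mu'|\le\mu^{-1}$ and $\pi_{\mu(t)}(t)\le\Theta^{-4}$. So \eqref{EqEffective} gives
\begin{equation}\label{EqWindow}
\int_{t_1}^{t_2}\|\sE[\widetilde\psi]\|_\infty\,dt\lesssim\int_{t_1}^{t_2}\frac{\Theta^2}{h}\big(h^{\kappa/2}+\Theta^{-4}\Lambda h^{\beta/2}\big)dt\lesssim\Theta^2\ell^\kappa+\Theta^{-2}\Lambda\ell^\beta .
\end{equation}
The same holds for $\delta\sE[\widetilde\psi]$ with an extra factor $\Upsilon$.

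$\bullet$ \emph{The a priori bound.} Take $u'=u$ and suppose first that $\beta<\beta_0$. By \eqref{EqPhi} and \eqref{EqWindow}, Lemma \ref{LemHolder} applies with
\[
W=\Phi(u),\quad\widetilde W=\Phi(\widetilde\psi),\quad\mathsf a=d(\widetilde\psi),\quad H\lesssim\Theta^2+\Theta^{-2}\Lambda,\quad\ell_0=\min(1,\Theta\mu_0).
\]
Since $\ell_0^{-\beta}\le1+\Theta^{-\beta}\Lambda/\eta_0$, we get
\[
\Lambda\le C\big(\Theta^2+[u(t_0)]_\beta+\Theta^{-\beta}\Lambda\big),
\]
with $C$ independent of $\Lambda$ and $\Theta$. A large $\Theta$ bounds $\Lambda$. If $\beta\ge\beta_0$, apply this first with the exponent $\beta_0/2$. That bounds $[\mathsf a]_{\beta_0/2}$, and the same argument then works with the exponent $\beta$.

$\bullet$ \emph{The difference.} Now $\Lambda$ is bounded, and constants may depend on it. Take $W=\Phi(u)-\Phi(u')$, whose $C^\beta$ norm is comparable to that of $\delta u$. Take $\widetilde W=\Phi(\widetilde\psi)-\Phi(\widetilde\psi')$ and $\mathsf a=d(\widetilde\psi)$. Then
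\[
(\partial_t-\mathsf aA)\widetilde W=\Phi'(\widetilde\psi)\sE[\widetilde\psi]-\Phi'(\widetilde\psi')\sE[\widetilde\psi']+\big(d(\widetilde\psi)-d(\widetilde\psi')\big)A\Phi(\widetilde\psi').
\]
The last term is $O(\|\delta u\|_\infty\,\mu(t)^{\beta-2})$ by Lemma \ref{LemPsi}. Lemma \ref{LemHolder} with $\ell_0=\mu_0$ gives
\[
\|\delta u\|_{C^\beta}\lesssim\|\delta u(t_0)\|_{C^\beta}+\Upsilon\big(\Theta^{-2}+\Theta^2|I|^{(\kappa-\beta)/2}\big)+\Theta^2\|\delta u\|_\infty .
\]
Moreover $\|\delta u\|_\infty\le\|\delta u(t_0)\|_\infty+\Upsilon|I|^{\beta/2}$. Choosing $\Theta$ large and then $|I|$ small, we can absorb the contribution of $\|\delta u\|_{C^\beta}$ to $\Upsilon$. A general $I$ is cut into a bounded number of such intervals.
\end{proof}

\step{Step 3. Global solutions.}

\begin{thm}\label{ThmPathwise}
Let $\bw$ be a tame enhanced noise and $T<\infty$. For every $u_0\in C^\beta(M)$ there is a unique solution $u\in C^\beta([0,T]\times M)$ driven by $\bw$ with $u(0)=u_0$. The map $u_0\mapsto u$ is Lipschitz on bounded sets. If smooth enhanced noises $\bw^j$ converge to $\bw$, the corresponding classical solutions $u^j$ converge to $u$ in $C^\beta([0,T]\times M)$, uniformly for $u_0$ in bounded sets.
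\end{thm}

\begin{proof}
Let $\bw^j\to\bw$, and take first a smooth $u_0$ in a given ball of $C^\beta(M)$. By tameness there is $Z$ such that $\|\bw\|_{[l-2,l+2]}<Z$ for infinitely many positive and infinitely many negative integers $l$.

Suppose that $\|\bw^j\|_{[l-2,l+2]}\le Z$. Consider the classical solution started from the constant $l$ at some time in $[0,T]$. As long as it stays in $[l-1,l+1]$, Lemma \ref{LemClassical} and Proposition \ref{PropHolder} bound its $\beta$-H\"older seminorm in terms of $Z$ and $T$. So it needs a time at least $T_0=T_0(Z,T)>0$ to reach $l\pm1$. By the comparison principle, $\max_Mu^j$ needs a time at least $T_0$ to go from $l$ to $l+1$. The same holds for $\min_Mu^j$ going from $l$ to $l-1$.

Choose more than $T/T_0$ of these integers above the values of the initial conditions, and as many below. For large $j$, all of them satisfy $\|\bw^j\|_{[l-2,l+2]}\le Z$. Hence the $u^j$ are bounded on $[0,T]\times M$, uniformly in large $j$ and in $u_0$. By Proposition \ref{PropHolder} they are bounded in $C^\beta$, and by Proposition \ref{PropRemainder} they satisfy \eqref{EqRemainder} on every subinterval, with uniform constants.

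For fixed $\mu$, the remainder $R_\mu$ is continuous under uniform convergence of $u$ and convergence of $\bw$. Mollifying $u_0$, we see that both bounds hold for all $u_0$ in the ball. So the $u^j$ are solutions in the sense of Definition \ref{DefSol}. By Proposition \ref{PropHolder} they form a Cauchy sequence in $C^\beta$, uniformly in $u_0$. The limit satisfies \eqref{EqRemainder}, so it is a solution driven by $\bw$. Uniqueness and Lipschitz dependence follow from Proposition \ref{PropHolder}.
\end{proof}

\section{Renormalisation}\label{SecRen}

Let $\zeta$ satisfy (N) and let $(\zeta_\eps)$ be a regularisation. We take $F^{(1)}[u]=f(u)\zeta_\eps$ and choose deterministic $F^{(2)},\dots,F^{(N)}$ by induction. Then $w^{(k)}_\mu$ is a polynomial of degree at most $k$ in $\zeta_\eps$.

We decrease $\alpha$ slightly, keeping it above $s$ and $\kappa$ and leaving $\lfloor1/\alpha\rfloor$ and $\lfloor2/\alpha\rfloor$ unchanged. This preserves (N) and does not affect the counterterms defined below. We may thus assume that $k\alpha\ne1$ and $k\alpha<2$ for all $k\le N$. Fix $s'\in(s,\alpha)$.

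Write $\|X\|_p$ for the norm of $L^p(\Omega)$. We use two facts on polynomials of degree at most $N$ in a Gaussian field \cite{Jan}. The first is hypercontractivity: $\|X\|_p\le p^{N/2}\|X\|_2$ for $p\ge2$. In particular $\|XX'\|_2\lesssim\|X\|_2\|X'\|_2$.

The second is the Poincar\'e inequality. Let $\partial_\zeta X$ be the random function on $\cM$ that represents the derivative of $X$ with respect to $\zeta_\eps$. Then $\|X-\E X\|_2\le\|\zeta'_\eps(\partial_\zeta X)\|_2$, where $\zeta'_\eps$ is an independent copy of $\zeta_\eps$. By (N) and the decomposition into bumps, we deduce that for every $\mu$
\begin{equation}\label{EqPoincare}
\|X-\E X\|_2\lesssim\mu^{\alpha-2}\int|\partial_\zeta X|_{s',\mu,y}\,dy .
\end{equation}
Here and below, $\partial_\zeta X$ is measured as a function with values in $L^2(\Omega)$. Indeed, by hypercontractivity and Kolmogorov's criterion, its $C^{s'}$ norm in this sense controls the second moment of its pathwise $C^s$ norm.

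\step{Step 1. Deterministic arguments.} We say that a family of random maps $T_\mu=T_\mu^\eps$ on $\cB_\mu$ has \emph{order $a$} if the following holds for all $j$ and $P$. Let $\psi\in\cB_\mu$, directions with $\|\phi_i\|_{5/2,\mu,z,P}\le1$, and a $\frac12$-bump $\varphi$ at $(\mu,z)$ be deterministic. Then $X:=\la D^jT_\mu[\psi](\phi_1,\dots,\phi_j),\varphi\ra$ converges in $L^2(\Omega)$ as $\eps\to0$, and
\begin{equation}\label{EqOrder}
\|X\|_2\le C_{j,P}\,\mu^a,\qquad|\partial_\zeta X|_{s',\mu,y}\le C_{j,P}\,\mu^{a-\alpha-n}\,\Gamma_\mu(y,z)^{-P},
\end{equation}
with constants that depend on none of $\eps,\mu,z,y,\psi,\phi_i,\varphi$.

\begin{prop}\label{PropOrder}
There are deterministic maps $F^{(2)},\dots,F^{(N)}$ as in the definition of a driver, with coefficients bounded uniformly in $t$, such that $w^{(k)}_\mu$ has order $k\alpha$ for all $k\le N$.
\end{prop}

\begin{proof}
Set $\chi:=G^*_\mu[\psi]\varphi$. For every $P$,
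\begin{equation}\label{EqChi}
|\chi|_{5/2,\mu,y}\lesssim\mu^{-n}\Gamma_\mu(y,z)^{-P},
\end{equation}
and its derivatives in $\psi$ obey the same bound. For $k=1$ we have $X=\zeta_\eps\big(D^j(f(\psi)\chi)\big)$. So \eqref{EqOrder} follows from (N) and \eqref{EqChi}, and convergence follows by approximation with smooth compactly supported test functions.

Let $k\ge2$ and assume the result for lower orders. We write $B_\nu=B_\nu^{(k)}$; it does not depend on $F^{(k)}$.

$\bullet$ \emph{The family $B_\nu$ has order $k\alpha-1$.} Since $K_\nu=\nu^{-2}J_{\gamma\nu}^2$, the function $\dot K_\nu v$ is a sum of three terms
\[
\nu^{-3}\int e_y\,\la v,\varphi_y\ra\,dy,
\]
where $e_y$ and $\varphi_y$ are bounded multiples of smooth bumps at $(\nu,y)$. So, for a bump $\varphi$ at $(\nu,z)$, the variable $\la B_\nu,\varphi\ra$ is a sum of terms
\[
\nu^{-3}\int\big\la Dw^{(i)}_\nu(G_\nu e_y),\varphi\big\ra\,\big\la w^{(i')}_\nu,\varphi_y\big\ra\,dy,\qquad i+i'=k .
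\]
The direction $G_\nu e_y$ is deterministic, and $\|G_\nu e_y\|_{5/2,\nu,z,P'}\lesssim\nu^{-n}\Gamma_\nu(y,z)^{-P'}$ for every $P'$. The induction hypothesis and hypercontractivity give the first bound in \eqref{EqOrder}. The Leibniz rule for $\partial_\zeta$ gives the second, and dominated convergence gives the limit.

Derivatives in $\psi$ fall on $w^{(i)}$, $G_\nu$ or $w^{(i')}$. By \eqref{EqScales} they cost at most a fixed power of $\Gamma_\nu(y,z)$, which is absorbed by taking $P'$ large. The decay in \eqref{EqChi} absorbs the same losses in the pairings with $\chi$ below.

$\bullet$ \emph{The counterterms.} The deterministic map
\[
Y_\nu:=K_\nu\,\E B_\nu
\]
is $O(\nu^{k\alpha-3})$ in $\cC^0$, uniformly in $\eps$. For $p\in T_xM$, let $\ell_z[p]$ be the time-independent function $x'\mapsto p\cdot\exp_x^{-1}(x')$, multiplied by a fixed radial cutoff that equals $1$ near $x$. Identify $\theta\in\R$ with a constant function, and set
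\[
\cT Y_\nu[\psi](z):=Y_\nu[\theta](z)+\mathbf 1_{k\alpha<1}\,DY_\nu[\theta]\big(\ell_z[p]\big)(z),\qquad\theta=\psi(z),\quad p=\nabla\psi(z).
\]
We define
\begin{equation}\label{EqCounterterm}
F^{(k)}[\psi]:=\int_0^{\mu_*}\cT Y_\nu[\psi]\,d\nu .
\end{equation}
This has the form $c^{(k)}(\cdot,\psi)+b^{(k)}(\cdot,\psi)\cdot\nabla\psi$.

Let us check that the integral converges for fixed $\eps$. The constants in Lemma \ref{LemFlow}(b) at the point $z$ are bounded by polynomials in $\sup_y\Gamma_1(y,z)^{-1}|\zeta_\eps|_{1/2,1,y}$, whose moments are bounded uniformly in $z$. So, in $\cC^{5/2}$, the function $Y_\nu[\theta]$ is $O(1)$ and the operator $DY_\nu[\theta]$ is $O(\nu^{-1})$, together with their derivatives in $\theta$. Also $\|\ell_z[p]\|_{5/2,\nu,z,1}\lesssim\nu|p|$, and $\ell_z$ depends smoothly on $z$. Hence the integrands defining $c^{(k)}$ and $b^{(k)}$, and their derivatives in $\theta$, are bounded and have Lipschitz constants $O(\nu^{-1})$ for the distance $\rho$. Their $C^{1/2}$ norms are $O(\nu^{-1/2})$, which is integrable. So $F^{(k)}$ has the required regularity.

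We now return to bounds that are uniform in $\eps$. By \eqref{EqIntegrated} and \eqref{EqCounterterm},
\begin{equation}\label{EqFourTerms}
\begin{split}
\la w^{(k)}_\mu,\varphi\ra={}&\int_\mu^{\mu_*}\la\cT Y_\nu,\chi\ra\,d\nu-\int_0^\mu\la Y_\nu-\cT Y_\nu,\chi\ra\,d\nu-\int_0^\mu\la\E B_\nu,L_\psi^*\chi\ra\,d\nu\\
&-\int_0^\mu(X_\nu-\E X_\nu)\,d\nu,\qquad\text{where }X_\nu:=\big\la B_\nu,(L^*_\psi+K_\nu)\chi\big\ra .
\end{split}
\end{equation}
The bounds below hold equally for the derivatives in $\psi$ of each integrand.

$\bullet$ \emph{The mean.} Since $\int|\chi|\lesssim\mu^2$ and $|\nabla\psi|\lesssim\mu^{-1}$, the first integrand in \eqref{EqFourTerms} is at most a multiple of
\[
\mu^2\nu^{k\alpha-3}\big(1+\mathbf 1_{k\alpha<1}\,\nu/\mu\big).
\]
As $k\alpha<2$, its integral over $\nu\ge\mu$ is $O(\mu^{k\alpha})$. The third integrand is $O(\nu^{k\alpha-1})$ by \eqref{EqPairing}.

For the second, fix a point $y$ and set $\phi^\flat:=\phi-\phi(y)$ and $\phi^\sharp:=\phi^\flat-\ell_y[\nabla\phi(y)]$. For $\nu\le\mu$, Taylor's formula gives
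\[
\|\phi^\flat\|_{5/2,\nu,y,P+2}\lesssim\frac\nu\mu\,\|\phi\|_{5/2,\mu,y,P},\qquad\|\phi^\sharp\|_{5/2,\nu,y,P+2}\lesssim\Big(\frac\nu\mu\Big)^2\|\phi\|_{5/2,\mu,y,P}.
\]
This applies to the directions. It also applies to $\psi$, because $\|\psi-\psi(y)\|_{5/2,\mu,y,2}\lesssim1$. Put $\theta=\psi(y)$, and note that $\theta+\lambda\psi^\flat\in\cB_\nu$ for $0\le\lambda\le1$. At the point $y$, the difference $Y_\nu-\cT Y_\nu$ equals
\[
\int_0^1DY_\nu[\theta+\lambda\psi^\flat](\psi^\flat)\,d\lambda\qquad\text{if }k\alpha>1,
\]
and
\[
DY_\nu[\theta](\psi^\sharp)+\int_0^1(1-\lambda)\,D^2Y_\nu[\theta+\lambda\psi^\flat](\psi^\flat,\psi^\flat)\,d\lambda\qquad\text{if }k\alpha<1 .
\]
The quantities $\theta$, $\psi^\flat$ and $\psi^\sharp$ are linear in $\psi$, so differentiation in $\psi$ preserves the gain in $\nu/\mu$. The second integrand is therefore $O(\mu\nu^{k\alpha-2})$ if $k\alpha>1$, and $O(\nu^{k\alpha-1})$ if $k\alpha<1$. In both cases its integral over $\nu\le\mu$ is $O(\mu^{k\alpha})$.

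$\bullet$ \emph{The fluctuation.} We have $|(L^*_\psi+K_\nu)\chi|_{1/2,\nu,y}\lesssim\nu^{-2}\mu^{-n}\Gamma_\mu(y,z)^{-P}$. Decompose this test function into bumps at scale $\nu$, and use the second bound in \eqref{EqOrder} for $B_\nu$. This gives
\[
|\partial_\zeta X_\nu|_{s',\nu,y}\lesssim\nu^{(k-1)\alpha-1}\mu^{-n}\Gamma_\mu(y,z)^{-P}.
\]
Passing to the $C^{s'}$ norm at scale $\mu$ costs a factor $(\mu/\nu)^{s'}$. The result is integrable at $\nu=0$, since $(k-1)\alpha\ge\alpha>s'$. Only the last term of \eqref{EqFourTerms} is random, so this proves the second bound in \eqref{EqOrder} for $w^{(k)}_\mu$. By \eqref{EqPoincare} at scale $\mu$, it also gives
\[
\|X_\nu-\E X_\nu\|_2\lesssim\mu^{\alpha+s'}\nu^{(k-1)\alpha-s'-1},
\]
whose integral is $O(\mu^{k\alpha})$. This completes the proof of the first bound.

$\bullet$ \emph{Convergence.} For fixed $\nu$, each integrand in \eqref{EqFourTerms} converges in $L^2(\Omega)$, because $B_\nu$ does. The bounds above are integrable and independent of $\eps$, so dominated convergence applies.
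\end{proof}

\step{Step 2. Uniformity in the arguments.} Let $\bw^\eps$ be the family of correctors just constructed.

\begin{prop}\label{PropChaining}
If $r$ is large enough, depending only on $n$ and $N$, then for every $p<\infty$ and every bounded interval $\cI$
\[
\sup_\eps\E\|\bw^\eps\|_\cI^p\le C,\qquad\lim_{\eps,\eps'\to0}\E\|\bw^\eps-\bw^{\eps'}\|_\cI^p=0,
\]
where $C$ depends on $\cI$ only through its length.
\end{prop}

\begin{proof}
Fix $k$, $j\le2$, a scale $\mu_1\in2^{-\mathbb N}\mu_*$ and a point $z_1$. Let $\mathcal S$ be the set of parameters $\xi=(\mu,\psi,\phi_1,\dots,\phi_j,\varphi)$ that occur in the definition of $\|\cdot\|_\cI$ with $\mu\in[\mu_1/2,\mu_1]$ and $z\in Q_{\mu_1}(z_1)$. Here $\varphi$ is an $r$-bump at $(\mu,z)$. Set
\[
X_\xi:=\mu_1^{-k\alpha}\big\la D^jw^{(k)}_\mu[\psi](\phi_1,\dots,\phi_j),\varphi\big\ra .
\]
For a large $P$, give $\mathcal S$ the distance
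\[
\frac{|\mu-\mu'|}{\mu_1}+\|\psi-\psi'\|_{5/2,\mu_1,z_1,P}+\sum_i\|\phi_i-\phi_i'\|_{5/2,\mu_1,z_1,P}+\mu_1^{n+2}\sup_y|\varphi-\varphi'|_{1/2,\mu_1,y}.
\]
The map $\xi\mapsto X_\xi$ is pathwise continuous. It is bounded and Lipschitz with values in $L^2(\Omega)$, uniformly in $\eps$, $\mu_1$ and $z_1$. To see this when $\mu'\le\mu$, first change $\mu$ to $\mu'$, using Lemma \ref{LemFlow}(a) and the orders of $w^{(k)}$ and $B^{(k)}$. Then change the other arguments, using Proposition \ref{PropOrder} and the convexity of $\cB_{\mu'}$.

To approximate a parameter within $h\le1/2$, only the region where $\Gamma_{\mu_1}(\cdot,z_1)\lesssim h^{-1/(P-6)}$ matters. It is covered by $O(h^{-C_n/P})$ balls of radius $\mu_1$. On each of them, the rescaled $C^r$ norms of the $\phi_i$, of $\mu_1^{n+2}\varphi$, and of $\psi$ minus the centre of $\cI$ are $O(h^{-6/(P-6)})$. By \cite{KT}, the unit ball of $C^r$ on a cylinder has an $h$-net in $C^{5/2}$ whose cardinality has logarithm $O(h^{-C_n/r})$. So, if $r$ and $P$ are large enough, $\mathcal S$ has $2^{-l}$-nets whose cardinalities have logarithm $O(2^{l/N})$.

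By hypercontractivity, the maximum of $m$ polynomials with $L^2$ norms at most $1$ has $L^p$ norm $O((p+\log m)^{N/2})$. In Dudley's chaining along these nets, level $l$ therefore contributes $O(2^{-l}2^{l/2})$ in $L^p$. It follows that $\sup_{\mathcal S}|X_\xi|$ is bounded in $L^p$, uniformly in $\eps$, $\mu_1$ and $z_1$. The tail of the chaining sum is uniformly small, and its first levels involve finitely many convergent variables. So $\sup_{\mathcal S}|X^\eps_\xi-X^{\eps'}_\xi|\to0$ in $L^p$.

Finally, cover $\cM$ by balls $Q_{\mu_1}(z_1)$, using $O(\mu_1^{-n-2})$ of them per unit of time. Then
\[
\|\bw^\eps\|_\cI^p\lesssim\sum_{k,j}\sum_{\mu_1,z_1}\mu_1^{p(\alpha-\kappa)}(1+|t_{z_1}|)^{-p}\sup_{\mathcal S}|X_\xi|^p,
\]
and similarly for differences. The weights are summable for large $p$, which proves both claims.
\end{proof}

\step{Step 3. Conclusion.} Set $c_\eps:=\sum_{k=2}^Nc^{(k)}$ and $b_\eps:=\sum_{k=2}^Nb^{(k)}$, with $c^{(k)}$ and $b^{(k)}$ given by \eqref{EqCounterterm}. They are deterministic and do not depend on $u_0$, $T$ or $\beta$.

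\begin{thm}\label{ThmMain}
Let $M$ be a closed manifold of any dimension, let $\zeta$ satisfy Assumption \textup{(N)}, and let $(\zeta_\eps)$ be a regularisation of $\zeta$. Let $0<\beta<\alpha$, and for $u_0\in C^\beta(M)$ let $u_\eps$ be the classical solution of \eqref{EqRen}.

\textup{(a)} For every $T<\infty$, the functions $u_\eps$ converge in probability in $C^\beta([0,T]\times M)$, uniformly for $u_0$ in bounded subsets of $C^\beta(M)$. The limit $u$ does not depend on the regularisation.

\textup{(b)} The correctors converge to an enhanced noise $\bw$ that is almost surely tame. Almost surely, for all $T$ and $u_0$, the limit $u$ is the unique solution driven by $\bw$ and started from $u_0$, and $u_0\mapsto u$ is Lipschitz on bounded sets.

\textup{(c)} The counterterms are invariant under every map $(t,x)\mapsto(t+t_0,\iota(x))$ that preserves $A$ and the law of $\zeta_\eps$, with $\iota$ a diffeomorphism. In particular they do not depend on $t$ if $\zeta_\eps$ is stationary in time. For $A=\Delta$ on a flat torus, if $\zeta_\eps$ is stationary and its law is invariant under $x\mapsto-x$, then $b_\eps=0$ and $c_\eps$ is a function of $u_\eps$ alone.
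\end{thm}

\begin{proof}
By Proposition \ref{PropChaining}, $\bw^\eps$ converges in $L^p(\Omega)$ for each seminorm. Every sequence $\eps\to0$ has a subsequence along which the convergence is almost sure, so the limit $\bw$ is an enhanced noise. Fatou's lemma gives
\[
\E\Big[\liminf_{l\to\pm\infty}\|\bw\|_{[l-2,l+2]}\Big]\le\sup_l\E\|\bw\|_{[l-2,l+2]}<\infty,
\]
so $\bw$ is tame. Theorem \ref{ThmPathwise}, applied along these subsequences, gives the convergence in (a) and the claims in (b). Interlacing two regularisations gives another one, so the limit is the same for both.

A diffeomorphism that preserves $A$ is an isometry. The maps in (c) therefore commute with $J_\mu$ and with the construction of $\ell_z$, and (c) follows from \eqref{EqCounterterm} by induction on $k$.
\end{proof}

\noindent\textbf{\textsf{Remarks. 1.}} The limit retains the noise. Indeed $w^{(1)}_\mu[\psi]=G_\mu(f(\psi)\zeta)$, so Definition \ref{DefSol} gives
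\[
u=\psi_\mu+G_\mu\big(f(\psi_\mu)\zeta\big)+O(\mu^{2\kappa})
\]
away from the ends of the time interval, when tested against $r$-bumps at scale $\mu$.

\smallskip
\noindent\textbf{\textsf{2.}} The symmetry $\zeta_\eps\to-\zeta_\eps$ shows that $F^{(k)}=0$ for odd $k\ge3$. In the range $2/5<\alpha<1/2$ of \cite{BM}, only $c^{(2)}$, $b^{(2)}$ and $c^{(4)}$ remain. For $A=\Delta$ and a stationary noise on a flat torus, \eqref{EqFourTerms} gives $\E w^{(k)}_{\mu_*}[\theta]=0$. With $w=w^{(1)}_{\mu_*}[\theta]$, the first counterterm is then the expected one:
\[
c^{(2)}(\theta)=-\E\big[f'(\theta)\,w\zeta_\eps+d'(\theta)\,w\Delta w+g(\theta)|\nabla w|^2\big].
\]

\smallskip
\noindent\textbf{\textsf{3.}} Theorem \ref{ThmPathwise} does not require a Gaussian noise, but we construct enhanced noises only in the Gaussian case. They differ from the data assumed in \cite{BM}, and we do not identify our solutions with those built from paracontrolled calculus or regularity structures. The counterterms are local in the unknown, since they only involve $u_\eps$ and $\nabla u_\eps$ at the point considered. In the absence of symmetries, we do not claim that they depend on $z$ only through a finite jet of the metric.

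\appendix
\section{Parabolic estimates}\label{AppLinear}

We use the maximum principle and the interior Schauder estimates \cite{Lie}, on balls of radius $\mu$ rescaled to unit size.

\begin{proof}[Proof of Lemma \ref{LemG}]
Fix $z$ and set $\mathsf e:=\exp\big(a\mu^{-1}J_\mu\rho(\cdot,z)\big)$ for a small $a>0$. The function $\rho(\cdot,z)$ is Lipschitz for $\rho$. So $\mathsf e$ is comparable to $e^{a\rho(\cdot,z)/\mu}$, and $|\partial_t\mathsf e|+|A\mathsf e|\lesssim a\mu^{-2}\mathsf e$. Take $\eta\le1$, and let
\[
\mathscr L_0:=\pm\partial_t-d(\psi)A+\mu^{-2}.
\]
If $a$ is small enough, then $\mathscr L_0\mathsf e\ge\frac12\mu^{-2}\mathsf e$. By the maximum principle and the Schauder estimates, $\mu^2\mathscr L_0$ is an isomorphism from the space with norm $\sup_y\mathsf e(y)^{-1}|v|_{5/2,\mu,y}$ to the space with norm $\sup_y\mathsf e(y)^{-1}|v|_{1/2,\mu,y}$. The bounds are uniform in $\mu$, $z$ and $\psi$.

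Between these spaces, $J^2_{\gamma\mu}-1$ has norm $O(\gamma^{1/2})$. This follows by interpolation, since it gains a factor $\gamma$ in the supremum norm and is bounded in the Lipschitz norm. The other terms in $\mu^2(L_\psi+K_\mu-\mathscr L_0)$ have norm $O(\eta)$. For the adjoint, with the opposite sign of $\partial_t$, they have norm $O(\eta+\mu)$, because $A^*-A$ has order one.

For small $\gamma$, $\eta$ and $\mu_*$, a Neumann series thus gives $G_\mu$ and $G_\mu^*$, with
\[
|G_\mu v|_{5/2,\mu,z}\lesssim\mu^2\sup_ye^{-a\rho(y,z)/\mu}|v|_{1/2,\mu,y},
\]
and the same bound for $G^*_\mu$. So both are local, and integration by parts shows that they are adjoint.

If $\psi\in\cB'_\mu$, the coefficients of $L_\psi$ and $L_\psi^*$ are bounded in the rescaled $C^r$ norms. The Schauder estimates for $L_\psi G_\mu v=v-K_\mu G_\mu v$, and for its adjoint version, give locality from $\cC^r$ to $\cC^{r+2}$. Derivatives in $\psi$ are handled by iterating $DG_\mu(\phi)=-G_\mu\,DL_\psi(\phi)\,G_\mu$.
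\end{proof}

\begin{proof}[Proof of Lemma \ref{LemPsi}]
Consider the map $\psi\mapsto\mu^2\big(\sE[\psi]+K_\mu(\psi-U)\big)$ between the spaces with norms $\sup_z|\cdot|_{r+2,\mu,z}$ and $\sup_z|\cdot|_{r,\mu,z}$. The function $\psi^0:=J_\mu U$ satisfies $|\psi^0-U(z)|_{r+2,\mu,z}\lesssim\omega_\mu(U)$, and the map has size $O(\omega_\mu(U))$ at $\psi^0$. Its derivative there has a bounded inverse by Lemma \ref{LemG}, and its second derivative is bounded on the unit ball around $\psi^0$.

For small $\eta_1$, the inverse function theorem gives a unique zero in a ball of fixed radius around $\psi^0$, at distance $O(\omega_\mu(U))$ from $\psi^0$. It depends smoothly on $\mu$ and $U$. Differentiating \eqref{EqPsi} gives \eqref{EqPsiDot}, and shows that the derivative of $\Psi_\mu$ in $U$ is $G_\mu K_\mu$.

Integrate this derivative along the segment from $U'$ to $U$. The bound on $\delta\psi_\mu$ follows at once. For the last bound, fix $z$ and write $\delta U=\delta U(z)+v$. We have $\|v\|_{0,\mu,z,1}\lesssim[\delta U]_\beta\mu^\beta$, which controls $(1-G_\mu K_\mu)v$ at $z$. For the constant part, $(1-G_\mu K_\mu)1=G_\mu L_\psi1$ is $O(\omega_\mu(U)+\omega_\mu(U'))$ by \eqref{EqPsi}.
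\end{proof}

\begin{proof}[Proof of Lemma \ref{LemHolder}]
Given $[t_1,t_2]$, let $v$ solve $\partial_tv=\mathsf aAv$ with $v(t_1)=W(t_1)$. The maximum principle gives $\|W(t_2)-v(t_2)\|_\infty\le H\ell^\beta$. Comparing $v$ with a mollification of $W(t_1)$ at scale $\ell$, it also gives
\begin{equation}\label{EqBarrier}
\|v(t)-W(t_1)\|_\infty\lesssim[W(t_1)]_\beta\,\ell^\beta,\qquad t\in[t_1,t_2].
\end{equation}
Let $h=\dist(x,x')$. The Krylov--Safonov estimate \cite{KS} states that, for $h\le\ell$, the increment $|v(t_2,x)-v(t_2,x')|$ is at most $C(h/\ell)^{\beta_0}$ times the oscillation of $v$ on $[t_1,t_2]\times B(x,2\ell)$. Here $C$ and $\beta_0>0$ depend only on $A$ and on the upper and lower bounds of $\mathsf a$. If $\mathsf a$ is bounded in a H\"older norm, the Schauder estimates allow us to take $\beta_0=1$. Together with \eqref{EqBarrier}, this gives for all $h$
\[
|W(t_2,x)-W(t_2,x')|\le2H\ell^\beta+C_1[W(t_1)]_\beta\,h^\beta\min(1,h/\ell)^{\beta_0-\beta}.
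\]
Choose $\Theta_1\ge1$ with $C_1\Theta_1^{\beta-\beta_0}\le1/2$. If $\Theta_1h\le\ell_0$, take $t_1=\max\big(t_0,t_2-(\Theta_1h)^2\big)$. Otherwise bound the increment by $2\|W\|_\infty$. We obtain
\[
\sup_t[W(t)]_\beta\le2\Theta_1^\beta\big(H+\ell_0^{-\beta}\|W\|_\infty\big)+C_1[W(t_0)]_\beta+\tfrac12\sup_t[W(t)]_\beta .
\]
This bounds the increments in space. Increments in time are then bounded by \eqref{EqBarrier} if $\ell\le\ell_0$, and by $2\|W\|_\infty$ otherwise.
\end{proof}

\end{document}
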